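# Non-uniqueness of viscosity solutions for uniformly elliptic equations with Hölder continuous coefficients

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the comparison principle fails for uniformly elliptic equations $F(x,D^2u)=0$ with Hölder continuous dependence on $x$. For every $n\ge24$ and $\alpha<1/25$ we construct a smooth operator, uniformly elliptic and $\alpha$-Hölder in $x$, whose Dirichlet problem in a ball has a continuum of viscosity solutions. The periodic cell problem and the ergodic problem under a Foster–Lyapunov condition can each have an interval of ergodic constants.

## 1. Introduction

Consider operators $F:\mathbb R^n\times\mathrm{Sym}(n)\to\mathbb R$ satisfying

$$\Lambda^{-1}\operatorname{tr}M'\le F(x,M+M')-F(x,M)\le\Lambda\operatorname{tr}M'\qquad(M'\ge0),\tag{E}$$

$$|F(x,M)-F(y,M)|\le C|x-y|^\alpha(1+|M|).\tag{H}$$

Continuous viscosity solutions of the Dirichlet problem in a ball exist [CKLS]. Whether they are unique for every $\alpha>0$, or under mere continuity in $x$, has been open since the late 1980s.

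**Previous results.** After the work of Jensen [Je] and Ishii [Is], Ishii and Lions [IL] proved comparison for $\alpha>1/2$. Trudinger [Tr] reached $\alpha\ge1/2-\varepsilon$, with $\varepsilon$ depending on the dimension and ellipticity. This range was revisited by Jensen and Święch [JS] and by Krylov [Kr], who describes it as the most general known uniqueness result. For convex or concave $F$, solutions are classical and every $\alpha>0$ suffices [CC].

The known counterexamples, due to Nadirashvili [Na] and Safonov [Sa] (see also [CPP]), have discontinuous coefficients. To our knowledge, none was known with continuous coefficients.

**Theorem 1.** *Let $n\ge24$ and $0<\alpha<1/25$. There are an operator $F\in C^\infty$ satisfying (E) and (H), and functions $u,v\in C^1(\mathbb R^n)$, all $10\mathbb Z^n$-periodic in $x$, such that*

$$F(x,D^2u)\ge1,\qquad F(x,D^2v)\le-1\qquad\text{in }\mathbb R^n$$

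*in the viscosity sense.*

Since $u-v$ attains its maximum, even comparison between strict sub- and supersolutions fails.

**Theorem 2.** *The operator of Theorem 1 has the following properties.*

*(a) For all large $R$ and every $|m|\le1/(4n\Lambda)$, the problem $F(Rx,D^2w)=0$ in $B_1$, $w=0$ on $\partial B_1$, has a viscosity solution $w\in C(\overline{B_1})$ with $w(0)=m$.*

*(b) Let $b(x)=-\varepsilon_0x/\sqrt{1+|x|^2}$, with $\varepsilon_0>0$ small. For every $|\lambda|<1/2$, the equation $F(x,D^2w)+b\cdot Dw=\lambda$ has a viscosity solution in $\mathbb R^n$ with $w=o(|x|^2)$ at infinity.*

*(c) For every $|\lambda|<1$, the equation $F(x,D^2w)=\lambda$ has a periodic viscosity solution.*

We use the standard notion of viscosity solution [CIL]. The preprint [Oh] announces a comparison principle for discontinuous Hamiltonians. We have not examined its framework, but by Theorem 1 no comparison principle for the standard notion can cover the class (E), (H).

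We do not determine the optimal exponent or dimension. We also do not treat the narrower class of Isaacs operators with uniformly bounded running costs.

**Method.** Biswas and Khan [BK] study ergodic Bellman equations. They use a function that dominates all others near infinity, so that contact points stay in a controlled region. They then obtain uniform bounds by normalization and compactness. For concave operators this gives a unique ergodic constant for any Hölder exponent.

In our construction a loosely similar domination occurs near a Cantor set $S$, and we use it against uniqueness. Writing $d=\operatorname{dist}(\cdot,S)$, we construct two functions, with $1<\beta<p<2$:

- a periodic function $W$ with $|D^2W|\asymp d^{p-2}$, which is a strict Pucci subsolution off $S$;
- a function $U$ with $|D^2U|\asymp d^{\beta-2}$, whose Hessian differences are uniformly indefinite.

Near $S$, the function $U$ dominates $W$. No test function can touch $U+W$ on $S$, so the definition of viscosity solution never sees the maximum of $W$. Theorem 2(b) then follows by the Lyapunov argument of [BK] itself.

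The main work is the construction of $U$. The use of Cartan cubics and of indefinite Hessian differences is due to Nadirashvili, Tkachev and Vlăduţ [NV, NTV]. Chu [Ch] recently constructed solutions with large singular sets, but with bounded Hessian. We need a Hessian that blows up almost like $1/d$, and we obtain it by repeatedly folding one singularity into many.

**Notation.** For a quadratic form $M$ and a subspace $E$, put

$$\iota_E(M)=\min\Big\{\max_{\omega\in E,\,|\omega|=1}M[\omega],\ \max_{\omega\in E,\,|\omega|=1}(-M[\omega])\Big\}.$$

This is positive exactly when $M|_E$ is indefinite. It increases with $E$ and is 1-Lipschitz for the operator norm $|M|$. We write $\iota=\iota_{\mathbb R^n}$.

Until the end of Section 7, $n=24$. Since $\alpha<1/25$, we can fix exponents with

$$1<\beta<p,\qquad n(p-1)<\vartheta<2-\beta,\qquad \alpha<\frac{p-\beta}{1+p-\beta}.\tag{1}$$

## 2. The basic singularity

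Let $\mathcal J$ be the Jordan algebra of Hermitian $3\times3$ octonion matrices, with inner product $\langle X,Y\rangle=\operatorname{tr}(X\circ Y)$. Let $V$ be its 26-dimensional traceless subspace. We use three standard facts [FK, Chapters III–V].

- Every element has the form $Y=\sum_{k=1}^3y_k\pi_k$, where the $\pi_k$ are orthonormal idempotents of trace one that sum to the unit.
- For $i\ne j$, there is an 8-dimensional space $\mathcal J_{ij}\subset V$ on which $Y\circ\omega=\frac12(y_i+y_j)\omega$.
- The largest eigenvalue $\lambda_{\max}(\zeta)$ is the maximum of $\langle\zeta,\pi\rangle$ over idempotents of trace one. In particular, it is convex.

On $V$, put $P(X)=\frac13\operatorname{tr}X^3$ and $G(X)=P(X)/|X|^2$. Then $D^2P(Y)[\omega]=2\langle Y\circ\omega,\omega\rangle$ is linear in $Y$, and $\nabla G$ is homogeneous of degree zero.

**Lemma 3.** *Let $Y,\zeta\in V$ with $\lambda_{\max}(\zeta)\le\frac13-c$, where $c>0$. If $E\subset V$ has codimension at most 7, then*

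$$\iota_E\big(D^2P(Y)-\langle\zeta,Y\rangle I\big)\ge c|Y|/2.$$

*Proof.* Put $a_k=y_k+\langle\zeta,Y\rangle$. For $\{i,j,k\}=\{1,2,3\}$, the form equals $-a_k|\omega|^2$ on $\mathcal J_{ij}$, and this space meets $E$ nontrivially. The weights $z_k=\frac13-\langle\zeta,\pi_k\rangle$ satisfy $z_k\ge c$, $\sum z_k=1$ and $\sum z_ka_k=0$. Hence both $\max a_k$ and $-\min a_k$ are at least $c\max|a_k|\ge c|Y|/\sqrt3$. ∎

Set $s_0=21/20$.

**Lemma 4.** *We have $\lambda_{\max}(\nabla G)\le\frac16$ and $|\nabla G|^2\le\frac16$. For every unit $e\in V$ and $0\le\nu\le11/10$,*

$$\lambda_{\max}\big(s_0\nabla G-\nu\langle\nabla G,e\rangle e\big)\le\tfrac13-\tfrac1{100}.\tag{2}$$

*Proof.* Let $|X|=1$. The eigenvalues of $X$ satisfy $x_k^3=x_k/2+P(X)$, so $\sum x_k^4=1/2$. The eigenvalues of $\nabla G(X)$ are

$$x_k^2-\tfrac13-2P(X)x_k=\tfrac16-\tfrac12(1-2x_k^2)^2.$$

Their squares sum to $\frac16-8P(X)^2$. This proves the first two claims, and (2) for $\nu=0$.

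By convexity it remains to treat $\nu=11/10$. Put $\tau=\sqrt6\,|\langle\nabla G,e\rangle|$, and note that $\lambda_{\max}(Z)\le\sqrt{2/3}\,|Z|$ on $V$. Apply this first to the second summand in (2), and then to the whole sum. The left side of (2) is at most

$$\min\Big\{\tfrac16(1.05+2.2\tau),\ \tfrac13\sqrt{1.1025-1.1\tau^2}\Big\}.$$

The first expression is below $0.322$ for $\tau\le0.4$, and the second is below $0.322$ for $\tau\ge0.4$. ∎

Fix $s_1\in(3-\beta,2)$ and put $c_1=(2-s_1)/12$. Call a smooth function $s:(0,\infty)\to[s_0,s_1]$ *admissible* if $|\rho s'(\rho)|\le c_1/20$. For such $s$, define

$$f(\rho)=\exp\Big(-\int_1^\rho s(r)\frac{dr}r\Big),\qquad K(x)=f(|x|)P(x),\qquad Y(x)=f(|x|)x.$$

The map $Y$ preserves directions, and the derivative of $\log|Y|$ with respect to $\log|x|$ is $1-s\in[-1,-\frac1{20}]$. So $Y$ is a diffeomorphism of $V\setminus\{0\}$, and

$$|DY(x)\dot x|\ge\frac{f(|x|)|\dot x|}{20},\qquad
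\frac{|Y(x)-Y(x')|}{|Y(x)|+|Y(x')|}\ge c\,\frac{|x-x'|}{|x|+|x'|},\tag{3}$$

with an absolute constant $c>0$. Direct differentiation gives

$$D^2K(x)[\omega]=D^2P(Y(x))[\omega]-s(|x|)G(Y(x))|\omega|^2\qquad(\omega\perp x).\tag{4}$$

**Lemma 5.** *If $E\subset V$ has codimension at most 5, then for $x,x'\ne0$,*

$$\iota_E\big(D^2K(x)-D^2K(x')\big)\ge\tfrac{c_1}2|Y(x)-Y(x')|,\qquad \iota_E(D^2K(x))\ge\tfrac{c_1}2|Y(x)|.$$

*Proof.* Define $g$ by $g(Y(x))=s(|x|)G(Y(x))$ and $g(0)=0$. With $\rho=|x|$ and $\hat x=x/\rho$,

$$\nabla g(Y(x))=s\nabla G(\hat x)+\frac{\rho s'}{1-s}P(\hat x)\hat x.$$

Thus $g$ is Lipschitz and $\lambda_{\max}(\nabla g)\le s_1/6+c_1=\frac13-c_1$. Averaging along a segment gives $g(Y)-g(Y')=\langle\zeta,Y-Y'\rangle$ with $\lambda_{\max}(\zeta)\le\frac13-c_1$. Apply (4) and Lemma 3 on $E\cap\{x,x'\}^\perp$. For the second inequality take $Y'=0$. ∎

## 3. A transition lemma

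Identify $\mathbb R^n$ with a 24-dimensional subspace of $V$ containing the traceless real diagonal matrices. Identify its orthogonal complement with $\mathbb C$. Fix an orthonormal basis $e_0,\dots,e_{n-1}$ of $\mathbb R^n$, with indices read modulo $n$.

Choose independent vectors $a,a'\in\mathbb R^n$ whose span contains no $e_j$, and put

$$q(x)=\langle a,x\rangle\langle a',x\rangle,\qquad Q=D^2q.$$

Let $e$ be one of the $e_j$. Put $\Pi=\mathbb R^n\cap e^\perp$ and $\Pi_a=\Pi\cap a^\perp$. The space $\Pi_a$ has codimension 4 in $V$. The form $Q$ vanishes on $\Pi_a$ and is indefinite on $\Pi$. Consequently, for $r\ge0$ and $m\in\mathbb R$,

$$\iota_{\Pi_a}(M)\ge cr,\quad|M|\le Cr\quad\Longrightarrow\quad\iota_\Pi(M+mQ)\ge c'(r+|m|),\tag{5}$$

where $c'>0$ depends only on $c$, $C$ and $Q$. Indeed, $\iota_\Pi(M+mQ)\ge\max\{cr,\ \iota_\Pi(Q)|m|-Cr\}$.

Fix a smooth cutoff $0\le\chi\le1$, equal to 1 on $[0,\frac12]$ and to 0 on $[1,\infty)$. For small $\rho_1>0$, put

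$$h(\rho)=\big(1-\chi(\rho/\rho_1)\big)\exp\Big(-\frac{11}{10}\int_\rho^\infty\chi(2r)\frac{dr}r\Big).$$

Then $h=0$ for $\rho\le\rho_1/2$, and $h=1$ for $\rho\ge1/2$. For $\rho\ge\rho_1$ we have $h>0$ and $0\le\rho h'\le\frac{11}{10}h$.

From now on we assume that **$s=s_0$ on $[\rho_1/8,10]$**. For $y\in\Pi$, $t\in\mathbb R$ and $\gamma=\phi e+\psi\in\mathbb Re\oplus\mathbb C$, define

$$\mathcal K(y,t,\gamma)=h(|y|)K(y+te)+(1-h(|y|))K(y+\gamma)+\eta\chi(|y|)(t-\phi)q(y+te).$$

Let $H=D_y^2\mathcal K$, a form on $\Pi$. In the next section, $\gamma$ will be a curve that passes through 0 many times. The last term of $\mathcal K$ distinguishes the different passages.

Let $\mathcal C_\epsilon$ be the closed cone of vectors $(\dot y,\dot t,\dot\gamma,m)$, with $\dot\gamma=\dot\phi e+\dot\psi$, such that

$$\dot\phi\in[-\epsilon,1+\epsilon]\,\dot t,\qquad|\dot\psi|\le3\eta|\dot t|,\qquad|\dot\gamma|+|\dot t-\dot\phi+m|\ge\tfrac\eta4|\dot t|.\tag{6}$$

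**Lemma 6.** *There are small positive constants $\eta,\rho_1,\epsilon,\delta_1,c$, independent of the admissible function $s$, with the following property. Suppose that*

$$\rho_1/4\le|y|,|y'|\le8,\qquad |y-y'|,|t|,|t'|,|\gamma|,|\gamma'|\le4\delta_1,$$

*and $(y-y',t-t',\gamma-\gamma',m)\in\mathcal C_\epsilon$. Then*

$$\iota_\Pi\big(H(y,t,\gamma)-H(y',t',\gamma')+\eta mQ\big)\ge c\big(|y-y'|+|t-t'|+|m|\big).$$

*Proof.* In this region $H$ is smooth and involves only $K=|x|^{-s_0}P$. We shall choose $\eta$ and $\rho_1$ so that

$$\iota_\Pi(\dot H+\eta mQ)>0\tag{7}$$

for $\rho_1/4\le|y|\le8$ and every nonzero $(\dot y,\dot t,\dot\gamma,m)\in\mathcal C_0$. Here $\dot H$ is the derivative of $H$ at $(y,0,0)$ in the direction $(\dot y,\dot t,\dot\gamma)$.

This suffices. If the lemma failed along a sequence $\epsilon,\delta_1,c\to0$, we could divide by $|y-y'|+|t-t'|+|m|$ and pass to a limit contradicting (7).

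Write $\rho=|y|$ and $\dot t-\dot\phi=\theta\dot t$, with $\theta\in[0,1]$. Then

$$\dot H=M_0+\eta\theta\dot t\,D_y^2(\chi q),$$

where $M_0$ comes from the first two terms of $\mathcal K$.

*Case 1: $\rho\ge\rho_1$.* By (4), the $y$-Hessian of those two terms equals $D^2P(\bar Y)-\bar gI$ on $\Pi\cap y^\perp$, where

$$\bar Y=hY(y+te)+(1-h)Y(y+\gamma),$$

$$\bar g=s_0hG(Y(y+te))+s_0(1-h)G(Y(y+\gamma))-\frac{h'}\rho\big(K(y+te)-K(y+\gamma)\big).$$

We may differentiate this identity on the fixed space $E=\Pi_a\cap\{y,\dot y\}^\perp$, which has codimension at most 6. On $E$ we obtain $M_0=D^2P(\dot Y)-\dot gI$, with

$$\dot Y=DY(y)\big(\dot y+h\dot te+(1-h)\dot\gamma\big),\qquad
\dot g=s_0\langle\nabla G,\dot Y\rangle-\rho h'f\,\langle\nabla G,\theta\dot te-\dot\psi\rangle.$$

Here $\nabla G=\nabla G(y)$, and we used $\partial_\omega K(y)=f\rho^2\partial_\omega G(y)$ for $\omega\perp y$.

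Since $e\perp y$, we have $\langle\dot Y,e\rangle=f(1-\theta+\theta h)\dot t$. In particular $|\dot Y|\ge fh|\dot t|$. Also $|\dot Y|\ge f|\dot y|/20$ by (3). Put

$$\nu=\frac{\theta\rho h'}{1-\theta+\theta h}\in[0,11/10].$$

Then

$$\dot g=\big\langle s_0\nabla G-\nu\langle\nabla G,e\rangle e,\ \dot Y\big\rangle+\rho h'f\langle\nabla G,\dot\psi\rangle.$$

The last term is at most $2\eta|\dot Y|$ in absolute value. For $\eta\le1/800$, Lemmas 3 and 4 give $\iota_E(M_0)\ge|\dot Y|/400$.

If $\rho\le1/2$, the other terms in (7) are multiples of $Q$ and vanish on $E$. If $\rho\ge1/2$, then $fh\ge1/10$, and their restriction to $E$ has norm at most $C\eta|\dot t|\le10C\eta|\dot Y|$. Fix $\eta$ small, independently of $\rho_1$. Then (7) holds unless $\dot y=0$ and $\dot t=0$. In that remaining case $\dot\gamma=0$ and $m\ne0$, and the form in (7) is $\eta mQ$, which is indefinite on $\Pi$.

*Case 2: $\rho_1/4\le\rho\le\rho_1$.* With $\dot x=\dot y+\dot\gamma$, we have on $\Pi$

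$$\dot H+\eta mQ=D^2\partial_{\dot x}K(y)+\eta(\dot t-\dot\phi+m)Q+D_y^2\big(h\langle\nabla K,\dot te-\dot\gamma\rangle\big).$$

The first term has norm at most $C\rho^{-s_0}|\dot x|$. By Lemma 5 and (3), its $\iota_{\Pi_a}$ is at least $c\rho^{-s_0}|\dot x|$. Since $|h^{(k)}|\le C\rho_1^{11/10-k}$ for $k\le2$, the last term has norm at most $C\rho_1^{1/20}|\dot t|$. Thus (5) gives

$$\iota_\Pi(\dot H+\eta mQ)\ge c\big(|\dot x|+\eta|\dot t-\dot\phi+m|\big)-C\rho_1^{1/20}|\dot t|,$$

with constants independent of $\rho_1$. By (6), the bracket is positive and at least $\eta^2|\dot t|/4$. Choosing $\rho_1$ small proves (7). ∎

We fix these constants for all $n$ choices of $e$, with $\delta_1\le\rho_1/4$.

## 4. Folding one singularity into many

Two parameters remain. The first, $\delta\in(0,\delta_1/10)$, will be fixed in Section 5 in terms of the constants already chosen. The second, $\kappa>0$, is then taken sufficiently small. Put $L=\lceil\kappa^{-\vartheta}\rceil$ and $N=2L+1$.

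**The profile.** Choose an admissible $s$ such that $s(\kappa\rho)=s(\rho)$, $s=s_0$ on $[\rho_1/8,10]$, and the mean of $s$ over a period in $\log\rho$ is $3-\beta$.

To do so, first take $s=s_1$ outside a part of the period whose logarithmic length is independent of $\kappa$. For small $\kappa$ its mean exceeds $3-\beta$. Then take a convex combination with the constant $s_0$.

With this choice,

$$K(\kappa x)=\kappa^\beta K(x),\qquad Y(\kappa x)=\kappa^{\beta-2}Y(x).$$

In particular $K\in C^1(V)$, with $K(0)=0$.

**The fold.** Choose a smooth, odd, 1-periodic function $\Phi$ with $\Phi(\tau)=\tau$ near 0, $\Phi>0$ on $(0,\frac12)$, and $-\epsilon\le\Phi'\le1$. Choose a smooth $\Psi$ with $\Psi=1$ on $[0,2]$, $\Psi=0$ on some interval $[R_0,\infty)$, and $-\epsilon\le\Psi'\le0$.

Put $\ell=\delta/(R_0L)\asymp\kappa^\vartheta$. By (1), $\kappa\ll\kappa^{2-\beta}\ll\ell$ as $\kappa\to0$. Define a smooth odd function $\phi$ by

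$$\phi(\ell\tau)=\begin{cases}\ell\,\Phi(\tau),&0\le\tau\le L,\\ \ell\,\big(\tau-L\Psi(\tau/L)\big),&\tau\ge L.\end{cases}$$

Put $\mu(t)=t-\phi(t)$. Then $-\epsilon\le\phi'\le1+\epsilon$, $|\mu|\le\delta$, and $\mu=0$ for $|t|\ge\delta$.

Take $\ell_*=c\ell$, with $c\le1$ independent of $\kappa$, such that $\ell_*|\mu''|\le1$ and $\ell_*^2|\mu'''|\le1$. Define

$$\psi(t)=\eta\ell_*\mu'(t)\exp(\mathrm it/\ell_*),\qquad\gamma(t)=\phi(t)e+\psi(t),\qquad\xi(y+te)=y+\gamma(t).$$

Then $|\xi(x)-x|\le2\delta$. Let $T=\{k\ell:k\in\mathbb Z,\ |k|\le L\}\subset[-\delta,\delta]$. The fold has two properties.

**(F1)** For $t_*\in T$, we have $\xi(x)=x-t_*e$ on $B(t_*e,8\kappa)$. Outside these balls, $|\xi|\ge8\kappa$.

Indeed, $\gamma(t)=(t-t_*)e$ for $|t-t_*|\le c\ell$. Elsewhere $|\gamma|\ge c'\ell$, because $|\Phi|+|1-\Phi'|$ vanishes only at integers and $\phi(t)\ge t-L\ell$ for $t\ge L\ell$.

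**(F2)** If $|m|\le4\kappa^{2-\beta}$, then $(y-y',t-t',\gamma(t)-\gamma(t'),m)\in\mathcal C_\epsilon$ for all $y,y',t,t'$.

To see this, note that $\psi'=\eta(\ell_*\mu''+\mathrm i\mu')\exp(\mathrm it/\ell_*)$. This and the bound on $\phi'$ give the first two conditions in (6). We also have

$$|\gamma'|\ge\max\{|1-\mu'|,\eta|\mu'|\}\ge\eta/2,\qquad|\gamma''|\le6/\ell_*.$$

Write $\Delta$ for differences. If $|\Delta t|\le\eta\ell_*/12$, Taylor's formula gives $|\Delta\gamma|\ge\eta|\Delta t|/4$. Otherwise $|m|\le|\Delta t|/2$ for small $\kappa$, and $|\Delta\gamma|+|\Delta\mu+m|\ge|\Delta t+m|\ge|\Delta t|/2$. This proves the third condition.

Now define, on $\mathbb R^n$,

$$K_e(y+te)=\mathcal K(y,t,\gamma(t)),\qquad\Omega_e=B_8\setminus\bigcup_{t_*\in T}\overline B(t_*e,2\kappa).$$

The function $K_e$ is $C^1$, and smooth off $Te$. The difference $K_e-K$ is supported in $B_2$. Moreover,

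$$K_e(x)=K(x-t_*e)+\eta t_*q(x)\qquad\text{on }B(t_*e,8\kappa),\quad t_*\in T.\tag{8}$$

**Lemma 7.** *(a) For $x\in\Omega_e$, the restriction of $D^2K_e(x)-D^2K(\xi(x))$ to $\Pi_a$ has norm at most $C_*\delta|Y(\xi(x))|$, where $C_*$ is independent of $\delta$ and $\kappa$.*

*(b) Let $x,x'\in\Omega_e$, $|x-x'|\le\delta_1$ and $|m|\le4\kappa^{2-\beta}$. Then $M=D^2K_e(x)-D^2K_e(x')+\eta mQ$ satisfies $\iota(M)\ge c|M|$, where $c>0$ may depend on $\kappa$.*

*Proof.* Call $x=y+te$ *exact* if $|t|\ge\delta$ or $|y|\le\rho_1/2$. At an exact point,

$$D^2K_e(x)=D^2K(\xi(x))+\eta\mu(t)Q\qquad\text{on }\Pi.\tag{9}$$

So (a) holds there. At the other points use the identity

$$K_e-K\circ\xi=h\big(K(y+te)-K(y+\gamma)\big)+\eta\chi\mu q.$$

Its $y$-Hessian is $O(\delta)$, since $|y|\ge\rho_1/2$. Also $|Y(\xi)|=|\xi|^{-1/20}\ge1/2$ at these points. This proves (a).

For (b), $D^2K_e$ is Lipschitz on the compact set $\overline{\Omega_e}$. It therefore suffices to prove $\iota_\Pi(M)\ge c(|x-x'|+|m|)$. If either point is not exact, this follows from Lemma 6 and (F2).

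Suppose both are exact. On $\{2\kappa\le|\xi|\le9\}$, the map $Y$ is bi-Lipschitz and $D^2K$ is Lipschitz. Hence (9), Lemma 5 and (5) give

$$\iota_\Pi(M)\ge c\big(|\Delta y|+|\Delta\gamma|+|\Delta\mu+m|\big).$$

By (F2), the right side controls $|\Delta t|$. It then controls $|m|\le|\Delta\mu+m|+2|\Delta t|$ as well. ∎

## 5. The dominating function

Put $S_0=\{0\}$ and $S_{j+1}=S_j+\kappa^jTe_j$. Define

$$S=\Big\{\sum_{j\ge0}\kappa^jt_je_j:t_j\in T\Big\},\qquad
U(x)=K(x)+\sum_{j\ge0}\sum_{z\in S_j}\kappa^{j\beta}(K_{e_j}-K)\Big(\frac{x-z}{\kappa^j}\Big).$$

Let $\omega_1,\omega_2,\omega_3\in\mathbb R^n$ be the three permutations of $\sqrt{3/2}\,\operatorname{diag}(2,-1,-1)$. They have norm 3 and sum zero, and $K(\omega_k)=K(\omega_1)>0$.

**Proposition 8.** *For small $\delta$, and then small $\kappa$, the function $U$ is $C^1$, is smooth off $S$, and has the following properties.*

*(i) On $B_4\setminus S$, we have $\iota(D^2U)\ge cd^{\beta-2}$ and $|D^kU|\le Cd^{\beta-k}$ for $k=2,3$.*

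*(ii) For $x,x'\in B_4\setminus S$, we have $\iota\big(D^2U(x)-D^2U(x')\big)\ge c\,|D^2U(x)-D^2U(x')|$.*

*(iii) For $x_0\in S$, $j\ge0$ and either sign,*

$$\pm\sum_{k=1}^3\big(U(x_0\pm\kappa^j\omega_k)-U(x_0)\big)\ge c\kappa^{j\beta}.$$

*Proof.* For each $j$, the balls $B(z,8\kappa^j)$, $z\in S_j$, are disjoint. The corresponding balls around the children $z+\kappa^jt_*e_j$ of $z$ lie in $B(z,\kappa^j)$. The $j$-th term of the series therefore has $C^1$ norm $O(\kappa^{j(\beta-1)})$, and $U\in C^1$.

Let $U_j$ be the partial sum containing the generations below $j$. By (8) and induction,

$$U_j(x)=K(x-z)+R_z(x)\qquad\text{on }B(z,8\kappa^j),\quad z\in S_j.$$

Here $R_z$ is a quadratic polynomial, and its dependence on the generation is suppressed. For the child $z'=z+\kappa^jt_*e_j$,

$$R_{z'}(x)=R_z(x)+\eta t_*\kappa^{j(\beta-2)}q(x-z).\tag{10}$$

Thus $D^2R_z=\eta\kappa^{j(\beta-2)}m_zQ$, where $m_{z'}=\kappa^{2-\beta}(m_z+t_*)$. It follows that $|m_z|\le2\kappa^{2-\beta}$.

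Later generations vanish on $z+\kappa^j\Omega_{e_j}$. Hence

$$D^2U(z+\kappa^j\hat x)=\kappa^{j(\beta-2)}\big(D^2K_{e_j}(\hat x)+\eta m_zQ\big)\qquad(\hat x\in\Omega_{e_j}).\tag{11}$$

Call the balls $B(z,4\kappa^j)$, $z\in S_j$, the cells of generation $j$. Each $x\in B_4\setminus S$ has a *level* $j$, the last generation with a cell containing it. Write $x=z+\kappa^j\hat x$ in that cell, so that $\hat x\in\Omega_{e_j}$. In particular $U$ is smooth near $x$. Put $X=\kappa^j\xi(\hat x)$, using the fold in direction $e_j$. By (F1),

$$4\kappa^{j+1}\le|X|\le5\kappa^j.$$

Also $d(x)\asymp\kappa^j$ and $|Y(X)|\asymp\kappa^{j(\beta-2)}$, with constants depending on $\kappa$. By (11) and Lemma 7(a),

$$|D^2U(x)-D^2K(X)|\le C_*\delta|Y(X)|\qquad\text{on }\mathbb R^n\cap\{a,e_j\}^\perp.\tag{12}$$

*Proof of (i).* The upper bounds follow from (11). The lower bound follows from (12) and Lemma 5 when $C_*\delta\le c_1/4$.

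*Proof of (ii).* Let $x,x'$ have levels $j\le j'$, and put $\delta_2=\delta_1/30$.

First suppose $|X-X'|\ge\delta_2(|X|+|X'|)$. The space $\mathbb R^n\cap\{a,e_j,e_{j'}\}^\perp$ has codimension at most 5 in $V$. Lemma 5, (3) and (12) give

$$\iota\big(D^2U(x)-D^2U(x')\big)\ge(cc_1\delta_2-C_*\delta)\big(|Y(X)|+|Y(X')|\big),$$

with $c$ absolute. The first factor is positive for small $\delta$, independently of $\kappa$. The second controls the norms of both Hessians. So (ii) holds in this case.

Now suppose $|X-X'|<\delta_2(|X|+|X'|)$. Then $|X|\le6\kappa^{j'}$. If $j<j'$, this forces $j'=j+1$, and (F1) gives $X=x-z''$ for some $z''\in S_{j'}$. In that case $4\le|x-z''|/\kappa^{j'}\le6$, so $(x-z'')/\kappa^{j'}\in\Omega_{e_{j'}}$.

Whether $j=j'$ or $j<j'$, both Hessians are therefore given by (11) in generation $j'$, possibly with different centres. The two rescaled points lie within $2\delta$ of $X/\kappa^{j'}$ and $X'/\kappa^{j'}$, respectively. Their distance is at most $11\delta_2+4\delta\le\delta_1$. Lemma 7(b) now gives (ii).

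*Proof of (iii).* Let $z_i\in S_i$ be the ancestors of $x_0$, so that $|x_0-z_i|\le2\delta\kappa^i$. Then $U(x_0)=\lim_iR_{z_i}(x_0)$, and (10) gives $|U(x_0)-R_{z_j}(x_0)|\le C\delta\kappa^{j\beta}$. At the points $x_0\pm\kappa^j\omega_k$ we have $U=U_j$. Since $\sum\omega_k=0$,

$$\sum_k\big(U(x_0\pm\kappa^j\omega_k)-U(x_0)\big)=\kappa^{j\beta}\big(\pm3K(\omega_1)+O(\delta+\kappa^{2-\beta})\big).$$

Both $K(\omega_1)$ and the implied constant are independent of $\delta$ and $\kappa$, because $K=|x|^{-s_0}P$ for $2\le|x|\le4$. This proves (iii). ∎

## 6. A periodic subsolution off $S$

We now work on the torus $\mathbb T=\mathbb R^n/10\mathbb Z^n$, and $d$ denotes the distance to $S$ there. Put $\sigma=\kappa^n$ and $\Theta=N\sigma^{p-1}$. By (1), $\Theta\asymp\kappa^{n(p-1)-\vartheta}\to\infty$ as $\kappa\to0$. We fix $\kappa$ so that all previous requirements hold and $\Theta\ge2$.

**Proposition 9.** *There is $W\in C^{1,p-1}(\mathbb T)$, smooth off $S$, such that*

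$$\lambda_{\max}(D^2W)\ge cd^{p-2},\qquad|D^2W|\le Cd^{p-2}\qquad\text{on }\mathbb T\setminus S.$$

*Proof.* The set $S$ is a product $\prod_{i=0}^{n-1}\Sigma_i$, where

$$\Sigma_i=\Big\{\sum_{k\ge0}\sigma^kt_k:t_k\in\kappa^iT\Big\}.$$

Let $\Sigma_i^k\subset\Sigma_i$ be the set of sums of the first $k$ terms. Its points are more than $4\sigma^k$ apart, since $\ell\gg\kappa$. Every point of $\Sigma_i$ is within $2\delta\sigma^k$ of $\Sigma_i^k$.

Fix a smooth even $\varrho\ge0$, supported in $[-2,2]$ and equal to 1 on $[-1,1]$. The function

$$\Theta\varrho(\tau)-\sigma^{p-2}\sum_{t\in\kappa^iT}\varrho\Big(\frac{\tau-t}\sigma\Big)$$

is even and has integral zero. It is therefore the second derivative of a smooth $g_i$ supported in $[-2,2]$. For $k\ge0$, define on $\mathbb R/10\mathbb Z$

$$g_{i,k}(\tau)=\sigma^{kp}\sum_{z\in\Sigma_i^k}g_i\Big(\frac{\tau-z}{\sigma^k}\Big),\qquad
\varrho_{i,k}(\tau)=\sigma^{k(p-2)}\sum_{z\in\Sigma_i^k}\varrho\Big(\frac{\tau-z}{\sigma^k}\Big).$$

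Then $g_{i,k}''=\Theta\varrho_{i,k}-\varrho_{i,k+1}$ and $|g_{i,k}^{(m)}|\le C\sigma^{k(p-m)}$ for $m\le2$.

Let $g_*$ be periodic with $g_*''=c_0-\varrho$, where $c_0=\frac1{10}\int\varrho$. Off $\Sigma_i$ the following sums are locally finite, and they telescope:

$$g_*''+\sum_{k\ge0}g_{i,k}''=c_0+(\Theta-1)\sum_{k\ge0}\varrho_{i,k}\ge c\operatorname{dist}(\cdot,\Sigma_i)^{p-2}.\tag{13}$$

For the inequality, take the largest $k$ with $\operatorname{dist}(\tau,\Sigma_i)\le\sigma^k/2$. For this $k$, $\varrho_{i,k}(\tau)=\sigma^{k(p-2)}$. If no such $k$ exists, use the term $c_0$.

For $R>2\sqrt n$, choose smooth cutoffs $\chi_k$ on $\mathbb T$, equal to 1 where $d\le R\sigma^k$ and to 0 where $d\ge2R\sigma^k$, with $|D^m\chi_k|\le C(R\sigma^k)^{-m}$. Put

$$W(x)=\sum_{i=0}^{n-1}\Big(g_*(x_i)+\sum_{k\ge0}\chi_k(x)g_{i,k}(x_i)\Big).$$

For $m\le2$, the $m$-th derivatives of the $k$-th term are $O(\sigma^{k(p-m)})$. That term vanishes where $d\ge2R\sigma^k$. This gives the stated regularity and the upper bound.

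Given $x\notin S$, choose $i$ with $\operatorname{dist}(x_i,\Sigma_i)\ge d(x)/\sqrt n$. If $x_i\in\operatorname{supp}g_{i,k}$, then $d(x)\le2\sqrt n\,\sigma^k$, so $\chi_k=1$ near $x$. By (13), the $i$-th summand of $W$ contributes at least $cd^{p-2}$ to $\partial_i^2W(x)$.

In the other summands, $\partial_i^2$ falls only on the cutoffs, and only indices with $d/2\le R\sigma^k\le d$ contribute. Their total contribution is at most $CR^{-p}d^{p-2}$ in absolute value. Here $c$ and $C$ are independent of $R$, so a large $R$ gives the lower bound. ∎

## 7. Proof of Theorem 1

Let $v$ be $U$ times a smooth cutoff that equals 1 on $B_3$ and is supported in $B_4$. Regard $v$ as a function on $\mathbb T$, and put

$$u=v+W,\qquad A=d^{p-2}.$$

The diameter of $\mathbb T$ is less than 25, so $A\ge1/25$.

**No contact on $S$.** Let $x_0\in S$. Since $W\in C^{1,p-1}$ and $\sum\omega_k=0$, Proposition 8(iii) gives

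$$\sum_k\big(u(x_0+\kappa^j\omega_k)-u(x_0)\big)\ge c\kappa^{j\beta}-C\kappa^{jp}\qquad(j\ge1).$$

If a $C^2$ function touched $u$ from above at $x_0$, the left side would be at most $C\kappa^{2j}$ for large $j$. This is impossible, since $\beta<p<2$. Likewise, no $C^2$ function touches $v$ from below at $x_0$. It therefore suffices to verify the two inequalities classically on $\mathbb T\setminus S$.

**The operator.** Let $\mathcal M(M)=\Lambda_0\operatorname{tr}M^+-\operatorname{tr}M^-$ be a Pucci operator. By Propositions 8 and 9, we can choose $\Lambda_0\ge1$ so large that $\mathcal M(D^2W)\ge2A$ off $S$, and

$$\mathcal M(\pm D^2U(x))\ge0,\qquad\mathcal M\big(D^2U(x)-D^2U(x')\big)\ge0\qquad(x,x'\in B_4\setminus S).$$

Write $r=r(x,x')$ for the distance on $\mathbb T$. For all $x,x'\notin S$,

$$\mathcal M(\pm D^2v(x))\ge-C,\qquad\mathcal M\big(D^2v(x)-D^2v(x')\big)\ge-Cr.\tag{14}$$

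The first inequality is clear. The second holds if both points lie in $B_3$, where $v=U$. It also holds if both lie outside $B_2$, where $D^2v$ is Lipschitz. In the remaining case $r\ge1$ and one Hessian is bounded, so it follows from the first inequality.

For a large constant $C_1$, define

$$F_0(x,M)=\inf_{x'\in\mathbb T\setminus S}\Big\{\mathcal M\big(M-D^2v(x')\big)+r(x,x')^\alpha\big(\tfrac14|M|+C_1\big)\Big\}.$$

This is finite by (14), and it satisfies (H). Since $r^\alpha/4\le1/2$, adding $M'\ge0$ to $M$ increases each expression in braces by between $\frac12\operatorname{tr}M'$ and $(\Lambda_0+1)\operatorname{tr}M'$. So $F_0$ satisfies (E). Taking $x'=x$ gives

$$F_0(x,D^2v(x))\le0\qquad(x\notin S).$$

We claim that $F_0(x,D^2u(x))\ge A(x)$ for $x\notin S$. Let $J$ denote the expression in braces at $M=D^2u(x)$, and write $d=d(x)$ and $A=A(x)$. Let $c_2\in(0,1/4)$ be small.

If $r\le c_2d^{1+p-\beta}$, then $r\le d/2$. By Proposition 8(i),

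$$|D^2v(x)-D^2v(x')|\le Crd^{\beta-3}\le Cc_2A.$$

Hence $J\ge\mathcal M(D^2W(x))-Cc_2A\ge A$, once $c_2$ is fixed small enough.

If $r>c_2d^{1+p-\beta}$, use (14), $|D^2W|\le CA$ and $r\le25r^\alpha$. For large $C_1$ they give

$$J\ge-CA+c\,d^{\alpha(1+p-\beta)}\big(|D^2u(x)|+C_1\big),$$

with $c$ and $C$ independent of $C_1$. For small $d$ we have $|D^2u|\ge cd^{\beta-2}$, because $D^2U$ dominates $D^2W$. By (1),

$$\alpha(1+p-\beta)+\beta-2<p-2.$$

So $J\ge A$ whenever $d\le d_0$, for some $d_0>0$ independent of $C_1$. For $d\ge d_0$, the same bound holds once $C_1$ is large. This proves the claim, and hence $F_0(x,D^2u)\ge1/25$ off $S$.

**Smoothing.** Take a smooth partition of unity $\{\theta_j\}_{j\ge0}$ on $\mathrm{Sym}(n)$, with uniformly bounded gradients, subordinate to the shells $j-1<\|M\|<j+1$ of the Hilbert–Schmidt norm. Let $F^{(j)}$ be a mollification of $F_0$ in $(x,M)$, at a radius at most 1, with $|F^{(j)}-F_0|\le\varepsilon$ on the $j$-th shell.

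Then $\tilde F=\sum\theta_j(M)F^{(j)}$ is smooth and periodic, satisfies (H), and differs from $F_0$ by at most $\varepsilon$. Moreover,

$$D_M\tilde F=\sum\theta_jD_MF^{(j)}+\sum(F^{(j)}-F_0)D\theta_j.$$

The last sum is $O(\varepsilon)$, so $\tilde F$ is uniformly elliptic for small $\varepsilon\le1/100$. The operator $F=100\tilde F-2$ proves the theorem for $n=24$.

For $n>24$, add the Laplacian in the extra variables, and let $u$ and $v$ be independent of them. ∎

## 8. Proof of Theorem 2

As in [CKLS], we approximate $F$ by operators for which comparison holds. For $k\ge1$ and $\tau\in[0,1]$, put

$$F_{k,\tau}(x,M)=\tau\sup_y\{F(y,M)-k|x-y|\}+(1-\tau)\inf_y\{F(y,M)+k|x-y|\}.$$

These operators are periodic, satisfy (E), and are $k$-Lipschitz in $x$ uniformly in $M$. We have $F_{k,0}\le F\le F_{k,1}$. As $k\to\infty$, $F_{k,\tau}\to F$ locally uniformly, and uniformly in $\tau$.

For each $F_{k,\tau}$, comparison and Perron's method apply to the Dirichlet problem in a ball. They also apply to bounded solutions of the discounted equation in $\mathbb R^n$ with a bounded Lipschitz drift [CIL, §§3–5]. We use these facts together with stability, the Krylov–Safonov estimates and the strong maximum principle [CC, Tr].

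**(a)** Let $w_{k,\tau}$ solve $F_{k,\tau}(Rx,D^2w)=0$ in $B_1$ with zero boundary values. This family is uniformly bounded and equicontinuous on $\overline{B_1}$. By uniqueness and stability, it depends continuously on $\tau$.

The function

$$R^{-2}\big(u(Rx)-\|u\|_\infty\big)+\frac{1-|x|^2}{2n\Lambda}$$

is a subsolution for $\tau=1$ and is nonpositive on $\partial B_1$. So $w_{k,1}(0)\ge1/(4n\Lambda)$ for large $R$. Using $v$ in the same way gives $w_{k,0}(0)\le-1/(4n\Lambda)$.

Choose $\tau_k$ with $w_{k,\tau_k}(0)=m$. A subsequential limit as $k\to\infty$ is the required solution.

**(b)** Take $\varepsilon_0$ so small that $|b\cdot Du|\le1/2$ and $|b\cdot Dv|\le1/2$. Let $w_{k,\tau}$ now be the bounded solution of

$$F_{k,\tau}(x,D^2w)+b\cdot Dw=w/k\qquad\text{in }\mathbb R^n.$$

Then $|w_{k,\tau}|/k\le C_0:=\sup|F(\cdot,0)|$, and $w_{k,\tau}(0)$ is continuous in $\tau$. Comparison with $u-\|u\|_\infty+k/2$ and with $v+\|v\|_\infty-k/2$ gives

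$$w_{k,1}(0)/k\ge\tfrac12-O(1/k),\qquad w_{k,0}(0)/k\le-\tfrac12+O(1/k).$$

For large $k$, choose $\tau_k$ with $w_{k,\tau_k}(0)=k\lambda$. Put $\bar w_k=w_{k,\tau_k}-k\lambda$. Then $\bar w_k(0)=0$ and

$$F_{k,\tau_k}(x,D^2\bar w_k)+b\cdot D\bar w_k=\lambda+\bar w_k/k.\tag{15}$$

We bound $\bar w_k$ by the argument of [BK, Section 3]. Let $\mathcal Lw=\mathcal M^+(D^2w)+b\cdot Dw$, where $\mathcal M^+$ is the maximal Pucci operator for (E). Then $\mathcal L(\pm\bar w_k)\ge-2C_0$. The function $|x|^2$ is a Lyapunov function: $\mathcal L|x|^2\to-\infty$ as $|x|\to\infty$.

For $\theta>0$, each function $\pm\bar w_k-\theta|x|^2$ attains its maximum. At a maximum point, $\theta\mathcal L|x|^2\ge-2C_0$, so that point lies in a closed ball $D_\theta$ independent of $k$. Therefore

$$|\bar w_k(x)|\le\max_{D_\theta}|\bar w_k|+\theta|x|^2.\tag{16}$$

Suppose $m_k=\max_{D_1}|\bar w_k|\to\infty$ along a subsequence. By (16) and the Hölder estimates, a further subsequence of $\bar w_k/m_k$ converges locally uniformly to a function $z$ with

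$$|z|\le1,\qquad\max_{D_1}|z|=1,\qquad z(0)=0,\qquad\mathcal L(\pm z)\ge0.$$

This contradicts the strong maximum principle.

So $\bar w_k$ is locally bounded and equicontinuous. By (15), a subsequential limit $w$ solves $F(x,D^2w)+b\cdot Dw=\lambda$. Passing to the limit in (16) for each $\theta$ gives $w=o(|x|^2)$.

**(c)** Repeat the proof of (b) with $b=0$, and with $k$ in place of $k/2$ in the two barriers. The discounted solutions are periodic by uniqueness. Normalizing by $m_k=\|\bar w_k\|_\infty$ then replaces (16). ∎
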